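\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rem}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Localization and Transport at All Times]{A Limit-Periodic Operator with Anderson Localization and Almost Ballistic Transport at All Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{81Q10 (47B36, 82B44)}

\begin{abstract}
We construct a limit-periodic Schr\"odinger operator on $l^2(\Z)$ with uniformly positive Lyapunov exponent which, for almost every phase, has a basis of exponentially decaying eigenfunctions. For every phase and at all large times its transport is ballistic, up to a loss that can be prescribed to grow as slowly as one wishes.
\end{abstract}
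\maketitle

\section{Introduction}

How much transport can a quantum system sustain if all of its states are bound? For a bounded real potential $V$, consider on $l^2(\Z)$ the operator
\[
(H_Vu)(n)=u(n+1)+u(n-1)+V(n)u(n).
\]
The spreading of a particle that starts at the origin is measured by the moments of order $\alpha>0$,
\[
M_\alpha(t)=\sum_{n\in\Z}|n|^\alpha\,|\langle\delta_n,e^{-itH_V}\delta_0\rangle|^2,
\]
and by the \emph{lower and upper transport exponents}
\[
\beta^-(\alpha)=\liminf_{t\to\infty}\frac{\ln(1+M_\alpha(t))}{\alpha\ln t},\qquad
\beta^+(\alpha)=\limsup_{t\to\infty}\frac{\ln(1+M_\alpha(t))}{\alpha\ln t}.
\]
Both lie in $[0,1]$, and ballistic motion gives the value $1$. The upper exponent detects occasional bursts of transport. The lower one is positive only if the particle keeps spreading on every time scale.

Simon \cite{S} proved that pure point spectrum implies
\begin{equation}\label{Simon}
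\lim_{t\to\infty}t^{-2}M_2(t)=0.
\end{equation}
Del Rio, Jitomirskaya, Last and Simon \cite{dRJLS} found an operator with exponentially decaying eigenfunctions for which $\limsup t^{-2}\ln t\,M_2(t)=\infty$. De Oliveira and Simsen \cite{dOS} obtained the same phenomenon for a Floquet operator, and Cedzich, Fillman and Vel\'azquez \cite{CFV} recently did so for extended CMV matrices. These examples have two features in common. The transport is proved along a sparse sequence of times. Also, the point spectrum is produced by a finite rank perturbation, so that it is not a property of an ergodic family.

Among ergodic families, the best known example of localization with transport is the random dimer model. Its averaged exponents are $\max\{0,1-\frac1{2\alpha}\}$ \cite{JSS,JS}; see \cite{NX} for recent results on random mosaic operators. There the transport comes from critical energies, at which the Lyapunov exponent vanishes. Point spectrum and positive lower exponents also coexist for critically decaying random potentials \cite{GKT}, whose eigenfunctions decay like powers.

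When the Lyapunov exponent is uniformly positive, $\beta^+$ may still be $1$ \cite{L2}, but the results on the lower exponent point the other way. Damanik and Tcheremchantsev \cite{DT} proved that it vanishes for one-frequency trigonometric polynomial potentials, whatever the irrational frequency. This was extended to rough sampling functions in \cite{JM} and, under regularity and equidistribution hypotheses, to other dynamics of zero entropy in \cite{HJ}. Two questions are left open by these works. Does a uniformly positive Lyapunov exponent force $\beta^-=0$, at least for almost periodic potentials? And if an ergodic family is almost surely Anderson localized, can (\ref{Simon}) be improved by some definite rate, at least along a sequence of times?

In this work we answer both questions in the negative with a single example. Given any function $f(t)\uparrow\infty$, we construct a limit-periodic family $H_\omega$ with the following properties:
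\begin{enumerate}
\item The Lyapunov exponent is bounded below by a positive constant on $\R$.
\item For a.e.\ $\omega$ the spectrum is pure point, and all eigenfunctions decay exponentially at a common rate.
\item For every $\omega$ and \emph{every} large $t$, the particle is found beyond distance $t/f(t)$ with probability at least $1/f(t)$.
\end{enumerate}
In particular, $\beta^-(\alpha)=1$ for all $\alpha>0$, without averaging over time or phase. We know of no earlier ergodic example in which a uniformly positive Lyapunov exponent coexists with $\beta^->0$.

The plan for (3) is taken from \cite{dOS,dRJLS}. One bounds from below the absolutely continuous part of a periodic approximant, uniformly in parameters that have not yet been chosen, and then chooses these parameters so that the resulting transport is visible. In those papers each step destroys the absolutely continuous part long before the next one becomes effective. Here one window of absolutely continuous spectrum must be kept open until the next takes over, while all other energies are being localized. The device that allows this is a perturbation which moves every eigenvalue except at one prescribed energy (Lemma~\ref{ScalingLemma}).

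Several other ideas are borrowed. Shifting a periodic potential by constants and concatenating the results is a technique of Avila \cite{A}; see also \cite{DGan}. Localization by periodic perturbations of increasing period goes back to P\"oschel \cite{P}, and random periodic layers were used in \cite{DGor}. Last \cite{L2} used the measure of the spectrum of approximants to produce transport. The spectral averaging of \cite{dOS} appears here in the finite volume form of a Wegner estimate \cite{W}, and the final step of the localization proof is the standard one of \cite{vDK}.

In Section~\ref{OperatorSection} we construct the operator and state the main result, Theorem~\ref{MainTheorem}. Positivity of the Lyapunov exponent and localization are proved in Section~\ref{SpectrumSection}. Section~\ref{InstabilitySection} contains the proof of transport.

\section{The Limit-Periodic Operator}\label{OperatorSection}

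We write $\|V\|$ for the sup norm of a potential and $|B|$ for the Lebesgue measure of $B\subset\R$. If $V$ has period $p$, its monodromy matrix $A_V(E)$ maps $(u(0),u(-1))$ to $(u(p),u(p-1))$ for solutions of $H_Vu=Eu$, and $\Delta_V=\operatorname{tr}A_V$. The polynomial $\Delta_V$ has $p$ simple real zeros, and $|\Delta_V|\ge2$ at its critical points. The spectrum $\Sigma_V=\{|\Delta_V|\le2\}$ is a union of $p$ closed intervals \cite{DF}.

For a finite interval $\Lambda\subset\Z$, let $H_{V,\Lambda}$ be the restriction of $H_V$ to $\Lambda$ and $D_{V,\Lambda}(z)=\det(H_{V,\Lambda}-z)$. If $\Lambda,\Lambda'$ are adjacent and $\Imm z=y\in(0,\frac12]$, then
\begin{equation}\label{Det}
|D_{V,\Lambda}(z)|\ge y,\qquad |D_{V,\Lambda\cup\Lambda'}(z)|\ge y^3\,|D_{V,\Lambda}(z)|\,|D_{V,\Lambda'}(z)|.
\end{equation}
Indeed, $\pm1/D_{V,\Lambda}$ is the corner entry of the resolvent. Moreover, $D_{V,\Lambda\cup\Lambda'}=D_{V,\Lambda}D_{V,\Lambda'}(1-RR')$ and $(1-RR')^{-1}=1+R'R''$, where $R,R',R''$ are diagonal entries of the resolvents on $\Lambda,\Lambda',\Lambda\cup\Lambda'$ at the sites next to the cut. Each of these entries is bounded by $1/y$.

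Let $\Omega$ be the group of dyadic integers with its Haar measure. A uniform limit $V$ of potentials whose periods are powers of $2$ extends to a continuous function on $\Omega$. We put $V_\omega(n)=V(\omega+n)$ and $H_\omega=H_{V_\omega}$. Denote by $L$ the Lyapunov exponent of this ergodic family and by
\[
\mathcal N(B)=\int_\Omega\langle\delta_0,\chi_B(H_\omega)\delta_0\rangle\,d\omega
\]
its density of states. The following facts are known; see \cite{DF}, and \cite{CS} for (ii).

\begin{Theorem}\label{KnownTheorem}
(i) $L(z)=\int\ln|z-x|\,d\mathcal N(x)$ for all complex $z$; in particular $L$ is upper semicontinuous. If $\Imm z>0$, then $n^{-1}\ln|D_{V_\omega,[a,a+n)}(z)|\to L(z)$ for a.e.\ $\omega$ and all $a\in\Z$.
\newline (ii) $\mathcal N(I)\le C/\ln(1/|I|)$ for all intervals $I$ with $|I|\le\frac12$.
\newline (iii) The spectral projections of $H_\omega$ are supported on the set of $E$ for which $H_\omega\psi=E\psi$ has a nonzero polynomially bounded solution.
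\end{Theorem}

Fix once and for all a sufficiently large power $\lambda$ of $4$, and let
\[
p_k=\lambda^{2^k},\qquad k\ge0.
\]
The intervals $[ap_k,(a+1)p_k)$, $a\in\Z$, are called \emph{$k$-cells}. The starting point of the construction is the $p_0$-periodic potential
\[
V^{(0)}(n)=4(-1)^n(\lambda+n),\qquad 0\le n<\lambda.
\]
We call $V$ \emph{admissible} if $\|V-V^{(0)}\|\le2$. Then $3\lambda\le(-1)^nV(n)\le9\lambda$, and the eigenvalues of every $H_{V,\Lambda}$ have modulus in $[\lambda,10\lambda]$.

Let $\|W-V^{(0)}\|\le1$ and $0\le E_*\le10\lambda$. Put $a=E_*-W$, so that $|a|\le20\lambda$, and $a(n)\ge1$ for odd $n$. Given $g:2\Z\to[1,\infty)$, define $W^g=E_*-a^g$ by
\begin{equation}\label{Scaling}
a^g(n)=\begin{cases}
\dfrac{a(n)}{g(n-1)g(n+1)}, & n \text{ odd},\\[3mm]
g(n)^2a(n)+g(n)\displaystyle\sum_\pm\frac{g(n\pm2)-g(n)}{a(n\pm1)}, & n\text{ even}.
\end{cases}
\end{equation}
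If $g=e^{s/2}$ at the even sites within distance $2$ of $n$, then $W^g(n)$ equals
\[
W_s(n):=E_*+e^{(-1)^ns}(W(n)-E_*).
\]

\begin{Lemma}\label{ScalingLemma}
(i) For each solution of $H_Wu=E_*u$ there is a unique solution of $H_{W^g}u^g=E_*u^g$ with $u^g=u/g$ on $2\Z$. The map $u\mapsto u^g$ is a linear bijection.
\newline (ii) Let $\mu(s)$, $0\le s\le\lambda^{-2}$, be the $j$-th eigenvalue of $H_{W_s,\Lambda}$. If $I$ is an interval with $\dist(I,E_*)\ge\delta>0$, then $\{s:\mu(s)\in I\}$ has diameter at most $2|I|/\delta$.
\end{Lemma}
\begin{proof}
(i) Since $a$ and $a^g$ do not vanish at odd sites, solutions are determined by their values on $2\Z$. For odd $n$ the equation forces
\[
u^g(n)=\frac{g(n+1)u(n-1)+g(n-1)u(n+1)}{a(n)}.
\]
For even $n$ we use $u(n)+u(n\pm2)=a(n\pm1)u(n\pm1)$ and get
\[
\sum_\pm u^g(n\pm1)=u(n)\sum_\pm\frac{g(n\pm2)-g(n)}{a(n\pm1)}+g(n)\sum_\pm u(n\pm1)=a^g(n)u^g(n).
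\]

(ii) The potential $W_s$ is admissible and the eigenvalues are simple. Let $\phi$ be a real normalized eigenvector, extended by zero. The sum $\sum(-1)^n\phi(n)(\phi(n+1)+\phi(n-1))$ cancels in pairs, so $\sum(-1)^n(W_s(n)-\mu)\phi(n)^2=0$. Hence
\[
\mu'(s)=\sum_n(-1)^n(W_s(n)-E_*)\phi(n)^2=(\mu(s)-E_*)\sum_n(-1)^n\phi(n)^2.
\]
The sign of $\mu$ does not depend on $s$. If $\mu>0$, then $|W_s-\mu|\ge3\lambda$ at odd sites. The part of $\phi$ on these sites thus has norm at most $2/(3\lambda)$, and the last sum is at least $\frac12$. If $\mu<0$, it is at most $-\frac12$ in the same way. Therefore $\mu-E_*$ keeps its sign, $\mu$ is monotone, and $|\mu'|\ge\delta/2$ while $\mu\in I$.
\end{proof}

The next lemma is the basic step of the construction. For $k\ge1$ write $p=p_k$ and $q=p^{1/4}$. We divide $[0,p)$ into the \emph{blocks} $[jq,(j+1)q)$, and call $[jq+2,(j+1)q-2)$ the \emph{core} of the $j$-th block.

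\begin{Lemma}\label{RefineLemma}
Let $W$ and $E_*$ be as above. Suppose that $W$ is $p$-periodic and that, up to translation, it has at most $q$ different restrictions to $(k-1)$-cells. Then there is a $p$-periodic $g$, with $1\le g\le\exp(p^{-11})$, such that $U=W^g$ has the following properties.
\begin{itemize}
\item[(a)] $\|U-W\|\le p^{-10}$.
\item[(b)] If $|E-E_*|\ge1/p$, then $H_{U,[0,p)}$ has at most $5p^{3/4}$ eigenvalues in $[E-p^{-14},E+p^{-14}]$.
\item[(c)] Let $\Lambda,\Lambda'\subset[q,p-q)$ be intervals of at most $q$ sites, with $\Lambda$ inside a core and $\dist(\Lambda,\Lambda')\ge2q$. If $\mu$ is an eigenvalue of $H_{U,\Lambda}$ with $|\mu-E_*|\ge1/p$, then $|\mu-\mu'|>p^{-17}$ for all eigenvalues $\mu'$ of $H_{U,\Lambda'}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\xi_j$ be independent and uniformly distributed in $[0,\frac12]$, and put $s_j=p^{-12}(j+\xi_j)\le p^{-11}$. Set $g=e^{s_j/2}$ on the $j$-th block and extend it periodically. Then $U=W_{s_j}$ on the $j$-th core. By (\ref{Scaling}), $\|U-W\|\le50\lambda p^{-11}$, which gives (a) because $p\ge\lambda^2$.

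For (b), call the interval $I$. A $(k-1)$-cell contains $q$ blocks, so $W$ has at most $q^2$ different restrictions to cores. Each restriction gives fewer than $q$ eigenvalue branches $\mu(s)$. By Lemma~\ref{ScalingLemma}, a branch stays in $I$ on a set of diameter at most $8p^{-13}$. Since $|s_j-s_{j'}|\ge p^{-12}/2$ for $j\ne j'$, this set contains at most one $s_j$. The cores therefore have at most $q^3=p^{3/4}$ eigenvalues in $I$ altogether. Their direct sum is a compression of $H_{U,[0,p)}$ of codimension $4p^{3/4}$, and (b) follows by interlacing.

For (c), fix $\Lambda$ in the $j$-th core, $\Lambda'$, and the indices of $\mu$ and $\mu'$. There are at most $(pq)^2q^2=p^3$ such choices. The eigenvalue $\mu'$ does not depend on $\xi_j$. Given the other variables, Lemma~\ref{ScalingLemma} shows that (c) can fail only if $s_j$ lies in a set of diameter $8p^{-16}$. This has probability at most $16p^{-4}$. As $16/p<1$, some choice of the $\xi_j$ satisfies (c).
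\end{proof}

We call such a $U$ a \emph{$k$-refinement of $W$ about $E_*$}. The energies $E_*$ will be supplied by the following lemma.

\begin{Lemma}\label{RootLemma}
Given an integer $r\ge1$ and $0<\eta<1$, there is $d=d(r,\eta)\in(0,\eta)$ with this property. If $V$ is admissible and has even period $p\ge1/d$, then $\Delta_V(E)=-1$ has $r$ solutions in $[\lambda,10\lambda]$ whose mutual distances lie in $(2d,\eta]$.
\end{Lemma}
\begin{proof}
The solutions are the eigenvalues of the Floquet matrix obtained from $H_{V,[0,p)}$ by adding the corner entries $e^{\pm2\pi i/3}$. Its off-diagonal part has norm at most $2$, so $p/2$ of them lie in $[\lambda,10\lambda]$. Hence some interval of length $\eta$ contains at least $\eta p/(20\lambda)$ of these.

Let $E\in[\lambda,10\lambda]$, and let $\nu$ be the number of eigenvalues of $H_{V,[0,p)}$ within $2d$ of $E$. The first inequality in (\ref{Det}), with $z=E+2di$, gives $2d\le(4d)^\nu(21\lambda)^p$. The Floquet matrix is a rank two perturbation of $H_{V,[0,p)}$. So the number of solutions within $2d$ of $E$ is at most
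\[
\nu+4\le p\Big(5d+\frac{\ln(42\lambda)}{\ln(1/4d)}\Big).
\]
For small $d$ this is less than $\eta p/(20\lambda r)$, and the $r$ solutions can be picked one after the other.
\end{proof}

Finally, we define our model. Let $r_0=1$ and
\[
r_m=2^m\lambda,\quad \eta_m=e^{-m^2}\quad(m\ge1),\qquad d_m=d(r_{m+1},\eta_{m+1})\quad(m\ge0).
\]
A sequence of integers $0=k_0<k_1<k_2<\cdots$ is \emph{allowed} if
\[
p_{k_m}\ge\max\{r_m^4,\ 1/d_{m-1},\ 1/d_m\},\qquad m\ge1.
\]
Given such a sequence, we build $p_{k_m}$-periodic potentials $V^{(m)}$. Stage $m$, which leads from $V^{(m)}$ to $V^{(m+1)}$, consists of three operations.

\smallskip
\noindent\emph{Shift.} If $m=0$, put $E_0=0$ and $\tau_{0,1}=0$. If $m\ge1$, let $E_{m,1},\dots,E_{m,r_m}$ be solutions of $\Delta_{V^{(m)}}=-1$ given by Lemma~\ref{RootLemma} with $(r,\eta)=(r_m,\eta_m)$. Put $E_m=E_{m,1}$ and $\tau_{m,i}=E_m-E_{m,i}$. Thus, for $m\geq 1$,
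\begin{equation}\label{Shifts}
|\tau_{m,i}|\le\eta_m,\qquad|\tau_{m,i}-\tau_{m,i'}|>2d_{m-1}\quad(i\ne i'),
\end{equation}
and all the potentials $V^{(m)}+\tau_{m,i}$ have discriminant $-1$ at $E_m$.

\smallskip
\noindent\emph{Refinement.} Let $U^{(m)}_{i,k_m}=V^{(m)}+\tau_{m,i}$. For every $k>k_m$, let $U^{(m)}_{i,k}$ be a $k$-refinement of $U^{(m)}_{i,k-1}$ about $E_m$. These choices are made before $k_{m+1}$ is used.

\smallskip
\noindent\emph{Concatenation.} Let $k=k_{m+1}$ and cut $[0,p_k)$ into $r_m$ equal parts, each a union of $(k-1)$-cells. Let $W^{(m)}$ be the $p_k$-periodic potential that equals $U^{(m)}_{i,k-1}$ on the $i$-th part. Then $V^{(m+1)}$ is a $k$-refinement of $W^{(m)}$ about $E_m$.

\smallskip
Since $\sum\eta_m+\sum p_k^{-10}<1$, all these potentials are within distance $1$ of $V^{(0)}$, so the lemmas do apply. Moreover, $V^{(m)}$ converges uniformly to a limit-periodic potential $V$. From now on $H_\omega$ is the family generated by this $V$.

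We say that the level $k$ \emph{belongs to stage $m$} if $k_m<k\le k_{m+1}$. Let $\mathcal F_{k_m}=\{V^{(m)}\}$, and $\mathcal F_k=\{U^{(m)}_{i,k}:1\le i\le r_m\}$ for $k_m<k<k_{m+1}$. On each $(k-1)$-cell, a member of $\mathcal F_k$ is within $p_k^{-10}$ of a member of $\mathcal F_{k-1}$, to which some $\tau_{m,i}$ has been added if $k-1=k_m$.

For $\omega\in\Omega$ let $\omega_k\in[0,p_k)$ be its residue modulo $p_k$. The $k$-cells \emph{of $\omega$} are the $k$-cells translated by $-\omega_k$. We sum the errors and the shifts above level $k$ and pass to the limit. This shows that, if $k$ belongs to stage $m$, then for each $k$-cell $C$ of $\omega$ there are $U\in\mathcal F_k$ and $c\in\R$ with
\begin{equation}\label{Cell}
|V_\omega(n)-U(n+\omega_k)-c|\le2p_k^{-20}\quad(n\in C),\qquad|c|\le2\eta_{m+1}.
\end{equation}

Our main result is the following.

\begin{Theorem}\label{MainTheorem}
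(i) For every allowed sequence, $L(E)\ge\ln\lambda-3>0$ for all $E\in\R$. For a.e.\ $\omega$ the operator $H_\omega$ has pure point spectrum, and each eigenfunction satisfies $|\psi(n)|\le C_\psi\lambda^{-|n|/9}$.
\newline (ii) Let $f:[0,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There are an allowed sequence and a time $t_0$ such that
\[
\sum_{|n|>t/f(t)}|\langle\delta_n,e^{-itH_\omega}\delta_0\rangle|^2\ge\frac1{f(t)}
\]
for all $\omega\in\Omega$ and all $t\ge t_0$.
\end{Theorem}

\noindent\textit{Remarks.} 1. Part (ii) gives $M_\alpha(t)\ge t^\alpha f(t)^{-\alpha-1}$ for $t\ge t_0$. With $f(t)=\ln(3+t)$ we get $\beta^-(\alpha)=1$ for all $\alpha>0$ and all $\omega$. The same then holds for the exponents defined with time or phase averages.
\newline 2. By (i) and (\ref{Simon}), $f$ cannot be taken bounded. Since $f$ is otherwise arbitrary, no general rate can be added to (\ref{Simon}), even along a sequence of times.
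\newline 3. Our potential has large amplitude, and its sampling function is only claimed to be continuous. The theorem says nothing about smooth quasi-periodic potentials, which are the subject of the upper bounds quoted in the Introduction.

\section{Pure Point Spectrum}\label{SpectrumSection}

Here we prove Theorem~\ref{MainTheorem}(i), beginning with a lower bound for determinants. Let $\gamma_0=\ln\lambda-2$, and define
\[
\gamma_k=\gamma_{k-1}-p_k^{-1/9}-\theta_k\ln\lambda,
\]
where $\theta_k=1/r_m$ if $k=k_{m+1}$ with $m\ge1$, and $\theta_k=0$ otherwise. Then
\[
\gamma:=\ln\lambda-3\le\gamma_k\le\ln\lambda.
\]
We say that a $p_k$-periodic $U$ is \emph{$k$-regular at $E$} if
\begin{equation}\label{Regular}
\ln|D_{U',[0,p_k)}(E+iy)|\ge\gamma_kp_k-5p_k^{3/4}\ln(1/y)
\end{equation}
whenever $0<y\le p_k^{-18}$ and $|U'-U|\le p_k^{-18}$ on $[0,p_k)$. Put $Z_{-1}=Z_0=\emptyset$ and $Z_m=(E_m-d_m,E_m+d_m)$ for $m\ge1$.

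\begin{Lemma}\label{RegularLemma}
The potential $V^{(m)}$ is $k_m$-regular outside $Z_{m-1}$. For $k_m\le k<k_{m+1}$, the potential $U^{(m)}_{i,k}$ is $k$-regular outside $Z_m\cup(Z_{m-1}+\tau_{m,i})$.
\end{Lemma}
\begin{proof}
We use induction on the level. The values of $V^{(0)}$ on $[0,\lambda)$ are at least $8$ apart. If $|U'-V^{(0)}|\le1$, the eigenvalues of $H_{U',[0,\lambda)}$ are therefore at least $2$ apart, and the $j$-th closest to $E$ is at distance at least $j-1$. Hence $|D_{U',[0,\lambda)}(E+iy)|\ge y\,(\lambda-1)!$, which implies (\ref{Regular}) for $k=0$. Adding a constant to a potential translates the set of its regular energies, so the claim for $U^{(m)}_{i,k_m}$ follows from the one for $V^{(m)}$.

Now let $k$ belong to stage $m$, let $U\in\mathcal F_k$ be a $k$-refinement of $W$, and let $E$ be one of the energies at which regularity is claimed. If $k<k_{m+1}$, then $W$ is $(k-1)$-regular at $E$. If $k=k_{m+1}$, then $E\notin Z_m$, and by (\ref{Shifts}) $E$ lies in at most one of the sets $Z_{m-1}+\tau_{m,i}$. In both cases, all but a fraction $\theta_k$ of the $(k-1)$-cells of $W$ carry a potential that is $(k-1)$-regular at $E$.

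Write $p=p_k$ and $y_0=p^{-18}$, and let $|U'-U|\le p^{-18}$. Then $|U'-W|\le p^{-9}=p_{k-1}^{-18}$. There are $p^{1/2}$ cells of level $k-1$ in $[0,p)$. We use (\ref{Regular}) on the regular ones, the first inequality of (\ref{Det}) on the others, and the second to join them. For large $\lambda$ this gives
\begin{align*}
\ln|D_{U',[0,p)}(E+iy_0)|&\ge(1-\theta_k)\gamma_{k-1}p-p^{1/2}(5p^{3/8}+3)\,18\ln p\\
&\ge\gamma_kp+1.
\end{align*}

It remains to lower $y_0$ to $y$. If $m\ge1$, then $|E-E_m|\ge d_m\ge1/p$. By Lemma~\ref{RefineLemma}(b), at most $5p^{3/4}$ eigenvalues of $H_{U',[0,p)}$ lie within $p^{-14}/2$ of $E$. This also holds for $m=0$, since there are no eigenvalues in $(-\lambda,\lambda)$. Each of these eigenvalues lowers the logarithm by at most $\ln(y_0/y)$. An eigenvalue at distance $x\ge p^{-14}/2$ lowers it by at most $y_0^2/(2x^2)\le2p^{-8}$, and all of those together by at most $1$. This proves (\ref{Regular}).
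\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}(i)]
We divide the argument into four steps.

\underline{Step 1}. The Lyapunov exponent. Let
\[
Y_m=[E_m-4\eta_{m+1},E_m+4\eta_{m+1}],\qquad Y=\limsup_{m\to\infty}Y_m.
\]
Then $|Y|=0$. By Theorem~\ref{KnownTheorem}(ii), $\mathcal N(Y_m)=O(m^{-2})$, so that $\mathcal N(Y)=0$ as well.

Fix $E\notin Y$, and let $k$ be large and belong to stage $m$. Then $E\notin Y_m\cup Y_{m-1}$. Recall that $d_m<\eta_{m+1}$. If $|c|\le2\eta_{m+1}$, it follows that $E-c$ lies neither in $Z_m$ nor in any $Z_{m-1}+\tau_{m,i}$. So (\ref{Cell}) and Lemma~\ref{RegularLemma} give
\begin{equation}\label{CellDet}
\ln|D_{V_\omega,C}(E+iy)|\ge\gamma p_k-5p_k^{3/4}\ln(1/y),\qquad0<y\le p_k^{-18},
\end{equation}
for every $\omega$ and every $k$-cell $C$ of $\omega$. By (\ref{Det}) and Theorem~\ref{KnownTheorem}(i),
\[
L(E+ip_k^{-18})\ge\gamma-p_k^{-1}(5p_k^{3/4}+3)\,18\ln p_k.
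\]
As $y\downarrow0$, $L(E+iy)$ decreases to $L(E)$ by monotone convergence. Hence $L(E)\ge\gamma$ for $E\notin Y$. Upper semicontinuity extends the bound to all $E\in\R$.

\underline{Step 2}. Choice of the phase. We have $\int\langle\delta_n,\chi_Y(H_\omega)\delta_n\rangle\,d\omega=\mathcal N(Y)=0$ for all $n$, so $\chi_Y(H_\omega)=0$ for a.e.\ $\omega$. Since $\omega_k$ is uniformly distributed, the Borel--Cantelli lemma shows that, for a.e.\ $\omega$,
\begin{equation}\label{Phase}
p_k^{3/4}\le\omega_k\le p_k-p_k^{3/4}\qquad\text{for all large }k.
\end{equation}
Fix $\omega$ with both properties. Let $E\in[-10\lambda,10\lambda]\setminus Y$, and let $\psi\ne0$ be a polynomially bounded solution of $H_\omega\psi=E\psi$. By Theorem~\ref{KnownTheorem}(iii), it suffices to prove that $|\psi(n)|\le\lambda^{-|n|/9}$ for large $|n|$.

\underline{Step 3}. Nonresonant intervals. Let $k$ be large and write
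\[
p=p_k,\qquad q=p_{k-2}=p^{1/4},\qquad \ell=p_{k-3}=p^{1/8}.
\]
For $x\in\Z$, let $\Lambda(x)=[a,b]$ be the union of the $(k-3)$-cell of $\omega$ containing $x$ and its two neighbors. Call it \emph{resonant} if $H_{V_\omega,\Lambda(x)}$ has an eigenvalue within $p^{-18}$ of $E$.

Suppose that $\Lambda(x)$ is not resonant. Replacing $E$ by $E+ip^{-19}$ then changes $\ln|D_{V_\omega,\Lambda(x)}|$ by at most $1$. We apply (\ref{CellDet}) at level $k-3$, together with (\ref{Det}), and find
\[
\ln|D_{V_\omega,\Lambda(x)}(E)|\ge3\gamma\ell-(15\ell^{3/4}+6)\,19\ln p-1=(3\gamma-o(1))\,\ell.
\]
Let $G=(H_{V_\omega,\Lambda(x)}-E)^{-1}$. By Cramer's rule,
\[
|G(x,a)|=\frac{|D_{V_\omega,[x+1,b]}(E)|}{|D_{V_\omega,\Lambda(x)}(E)|}\le(20\lambda)^{2\ell}e^{-(3\gamma-o(1))\ell}\le\tfrac12\lambda^{-\ell/2},
\]
because $\lambda$ is large. The same bound holds for $G(x,b)$. Since $\psi(x)=-G(x,a)\psi(a-1)-G(x,b)\psi(b+1)$, we obtain
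\begin{equation}\label{Decay}
|\psi(x)|\le\lambda^{-\ell/2}\max_{|x'-x|\le2\ell}|\psi(x')|.
\end{equation}

\underline{Step 4}. Conclusion. By (\ref{Phase}) at level $k-3$, $\Lambda(0)=\Lambda(1)$. One of $\psi(0),\psi(1)$ is nonzero and $\psi$ is polynomially bounded, so (\ref{Decay}) shows that $\Lambda(0)$ is resonant for all large $k$.

We claim that $\Lambda(x)$ is not resonant if $\frac12p^{1/3}\le|x|\le2p^{2/3}$. Put $\Lambda=\Lambda(0)+\omega_k$ and $\Lambda'=\Lambda(x)+\omega_k$. By (\ref{Phase}) at level $k$, both lie in $[q,p-q)$, and their distance exceeds $2q$. The blocks at level $k$ are $(k-2)$-cells and $q^{3/4}=\ell^{3/2}$. So (\ref{Phase}) at level $k-2$ shows that $\Lambda$ lies in a core.

Take $m$, $U$ and $c$ as in (\ref{Cell}) for the $k$-cell containing the origin. If $\Lambda(x)$ were resonant, then $H_{U,\Lambda}$ and $H_{U,\Lambda'}$ would have eigenvalues $\mu$ and $\mu'$ within $2p^{-18}$ of $E-c$. Since $|E-c-E_m|\ge2\eta_{m+1}\ge2/p$, we would have $|\mu-E_m|\ge1/p$ and $|\mu-\mu'|\le4p^{-18}$. This contradicts Lemma~\ref{RefineLemma}(c), and the claim is proved.

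Every large $|n|$ satisfies $p_k^{1/3}\le|n|\le p_k^{2/3}$ for some $k$. Starting at $n$, we can apply (\ref{Decay}) $\lfloor|n|/4\ell\rfloor$ times without leaving the range of the claim. As $\ell\le|n|^{3/8}$,
\[
|\psi(n)|\le\lambda^{-|n|/8+\ell/2}\max_{|x|\le2|n|}|\psi(x)|\le\lambda^{-|n|/9}
\]
for large $|n|$.
\end{proof}

\section{Dynamical Instability}\label{InstabilitySection}

This section contains the proof of Theorem~\ref{MainTheorem}(ii). Two facts are needed. First, a periodic potential whose spectrum has measure at least $w$ produces transport with constants that depend on $w$, but not on the period. Second, the measure of the spectrum of $V^{(m+1)}$ has a lower bound that does not depend on $k_{m+1}$. The latter plays the role of the uniform decomposition lemma of \cite{dOS}.

\subsection{Preliminary Lemmas}
The estimate used in \cite{dOS,dRJLS,L2} controls time averages. To deal with individual times we use instead that polynomials of degree much smaller than $t$ cannot follow $e^{-itE}$.

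\begin{Lemma}\label{PolyLemma}
There is an absolute constant $C$ such that, for all complex polynomials $P,Q$ of degree at most $N\ge1$, all intervals $J$, $t>0$ and $0<\varepsilon<1$, the set
\[
B=\{E\in J:\dist(e^{-itE},P(E)+\R\,Q(E))\le\varepsilon\}
\]
satisfies $|B|\le C\sqrt\varepsilon\,|J|+CN/(\sqrt\varepsilon\,t)$.
\end{Lemma}
\begin{proof}
If $Q\equiv0$, replacing it by $1$ only enlarges $B$, so assume $Q\not\equiv0$. Away from the zeros of $Q$ the distance equals $|h_1\cos tE+h_2\sin tE+h_3|$, where
\[
h_1=\frac{\Imm Q}{|Q|},\qquad h_2=\frac{\Rem Q}{|Q|},\qquad h_3=\frac{\Imm(P\overline Q)}{|Q|}.
\]
For each real $c$, the equation $h_j=c$ implies a polynomial equation of degree at most $4N$. So either it has at most $4N$ solutions, or $h_j$ is locally constant. Cut $J$ at the zeros of $Q$ and, for those $h_j$ that are not locally constant, at the points where $h_j\in\varepsilon\Z\cap[-3,3]$. This gives $O(N/\varepsilon)$ open intervals.

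Suppose that one of them, $J'$, contains a point $E'\in B$. Then $|h_j(E')|\le2$ for all $j$, so each $h_j$ varies by at most $\varepsilon$ on $J'$. Hence, on $B\cap J'$,
\[
|h_1(E')\cos tE+h_2(E')\sin tE+h_3(E')|\le4\varepsilon.
\]
Since $h_1^2+h_2^2=1$, this gives $|B\cap J'|=O(\sqrt\varepsilon\,(|J'|+1/t))$. It remains to sum over $J'$.
\end{proof}

The next lemma is a variant of an estimate of Last \cite{L1}.

\begin{Lemma}\label{LevelLemma}
If $U$ is periodic and $K\ge1$, then $|\{E:|\Delta_U(E)|\le2K\}|\le eK\,|\Sigma_U|$.
\end{Lemma}
\begin{proof}
The real line is divided into intervals that run from a zero $x_0$ of $\Delta_U$ to an adjacent critical point or to infinity. Consider one of them, say to the right of $x_0$; on it $|\Delta_U|$ increases. Let $b$ be its point with $|\Delta_U(b)|=2$, and let $x\ge b$ be its last point with $|\Delta_U(x)|\le2K$.

Write $\Delta_U=(E-x_0)h$. The function $h'/h$ decreases on $[x_0,x]$, since all zeros of $h$ are real. At $x$ it is at least $-1/(x-x_0)$, since $\Delta_U'/\Delta_U\ge0$ there. Thus $|h(b)|\le e|h(x)|$, and
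\[
x-x_0\le\frac{2K}{|h(x)|}\le\frac{2eK}{|h(b)|}=eK(b-x_0).
\]
Summing over the intervals proves the lemma.
\end{proof}

\subsection{Borel Transforms}
Given a bounded potential $U$, let $F_\pm(z)$ be the diagonal entry at $\pm1$ of the resolvent of the restriction of $H_U$ to $\{\pm n\ge1\}$. We write $F_\pm(E)$ for the boundary values $F_\pm(E+i0)$, which exist a.e. The following facts are standard \cite{DF,Lo}.
\begin{itemize}
\item The $F_\pm$ are Borel transforms of probability measures, and hence $|\{E:|F_\pm(E)|>K\}|\le C/K$ with an absolute constant $C$.
\item The absolutely continuous part of the spectral measure of $\delta_0$ has density
\begin{equation}\label{Density}
\rho(E)=\frac1\pi\,\frac{\Imm F_+(E)+\Imm F_-(E)}{|U(0)-E-F_+(E)-F_-(E)|^2}.
\end{equation}
\item If $U$ is periodic, then for a.e.\ $E\in\Sigma_U$ one has $\Imm F_+=\Imm F_-=1/(2\pi\rho)$. Moreover, $(1,-F_-)$ and its conjugate are eigenvectors of $A_U(E)$ with unimodular eigenvalues.
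\end{itemize}
In the periodic case it follows that $\int_{\Sigma_U}dE/\Imm F_\pm\le2\pi$, and that $\|A_U^j\|\le(1+|F_-|^2)/\Imm F_-$ for all $j$. So for each $\delta>0$ there is $K=K(\delta)\ge1$, independent of $U$ and of its period, such that
\begin{equation}\label{Weak}
|F_\pm(E)|\le K\quad\text{for }E\in\R\text{ outside a set of measure }\delta,
\end{equation}
and, if $U$ is periodic,
\begin{equation}\label{WeakPeriodic}
\Imm F_\pm(E)\ge\frac1K,\qquad\sup_j\|A_U(E)^j\|\le K
\end{equation}
for $E\in\Sigma_U$ outside a set of measure $\delta$.

We denote by $\Pi_R$ the projection onto the sites $|n|>R$.

\begin{Lemma}\label{TransportLemma}
For every $w>0$ there is $\kappa=\kappa(w)\in(0,1)$ with this property. Let $\|\tilde V\|,\|U\|\le10\lambda$, where $U$ is periodic and $|\Sigma_U|\ge w$. If $\tilde V=U$ on one of the half-lines $\{\pm n\ge1\}$, then
\[
\|\Pi_{\kappa t}\,e^{-itH_{\tilde V}}\delta_0\|\ge\kappa\qquad\text{for all }t\ge1/\kappa.
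\]
\end{Lemma}
\begin{proof}
Write $H=H_{\tilde V}$ and $J=[-11\lambda,11\lambda]$. One of the functions $F_\pm$ of $\tilde V$ is also that of $U$. We apply (\ref{Weak}) to $\tilde V$ and (\ref{WeakPeriodic}) to $U$, with $\delta=w/4$. By (\ref{Density}), there is a set $S\subset J$ with $|S|\ge w/2$ on which the density $\rho$ for $H$ satisfies $\rho\ge\rho_0$. Here $\rho_0>0$ depends only on $w$ and $\lambda$.

Let $N\geq1$. Every vector supported in $[-N,N]$ is of the form $P(H)\delta_0+Q(H)\delta_1$, with polynomials of degree at most $N$. Choose them so that
\[
\Pi_Ne^{-itH}\delta_0=(e^{-itH}-P(H))\delta_0-Q(H)\delta_1.
\]
Let $\mathcal M(E)$ be the density of the absolutely continuous part of the matrix spectral measure of $(\delta_0,\delta_1)$. It is real and positive semidefinite, with $\mathcal M_{00}=\rho$. Hence, for $E\in S$ and all complex vectors $v=(v_0,v_1)$,
\[
\langle v,\mathcal Mv\rangle\ge\rho\,|v_0+xv_1|^2,\qquad x=\mathcal M_{01}/\mathcal M_{00}\in\R.
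\]
Taking $v=(e^{-itE}-P,-Q)$, we obtain
\[
\|\Pi_Ne^{-itH}\delta_0\|^2\ge\rho_0\int_S\dist(e^{-itE},P(E)+\R\,Q(E))^2\,dE.
\]
Let $C$ be the constant of Lemma~\ref{PolyLemma}. Choose $\varepsilon$ with $C\sqrt\varepsilon\,|J|\le w/8$, and then $\kappa$ with $C\kappa/\sqrt\varepsilon\le w/8$ and $\kappa^2\le\rho_0\varepsilon^2w/4$. For $N=\lfloor\kappa t\rfloor$, the distance exceeds $\varepsilon$ on a subset of $S$ of measure at least $w/4$. The right side is thus at least $\kappa^2$.
\end{proof}

\subsection{Variation of the Potential}
If $U$ and $U'$ are $p$-periodic, then $\Sigma_U$ lies within $\|U-U'\|$ of $\Sigma_{U'}$, which has at most $p$ components. Therefore $|\Sigma_U\setminus\Sigma_{U'}|\le2p\|U-U'\|$. A $k$-refinement thus removes a set of measure at most $2p_k^{-9}$ from the spectrum, and
\begin{equation}\label{Loss}
|\Sigma_{U^{(m)}_{i,j}}\setminus\Sigma_{U^{(m)}_{i,k}}|\le4p_j^{-18},\qquad k_m\le j\le k.
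\end{equation}

\begin{Lemma}\label{WindowLemma}
Let $m\ge1$, and suppose that $k_1,\dots,k_m$ and the potentials $U^{(m)}_{i,k}$ have been fixed. There is $w_{m+1}>0$ such that $|\Sigma_{V^{(m+1)}}|\ge w_{m+1}$ for every sufficiently large choice of $k_{m+1}$.
\end{Lemma}
\begin{proof}
We write $U_{i,k}=U^{(m)}_{i,k}$ and $r=r_m$, and regard $U_{i,k}$ as $p_k$-periodic.

\underline{Step 1}. The energy $E_m$. The monodromy of $U_{i,k_m}$ at $E_m$ has trace $-1$, and so has eigenvalues $e^{\pm2\pi i/3}$. The bijection of Lemma~\ref{ScalingLemma}(i) commutes with translation by $p_k$. Hence the monodromy of $U_{i,k}$ at $E_m$ is similar to the $(p_k/p_{k-1})$-th power of that of $U_{i,k-1}$. The exponent is a power of $2$, so
\[
\Delta_{U_{i,k}}(E_m)=-1\qquad\text{for all }k\ge k_m.
\]

The transfer matrices of $U_{i,k_m}$ at $E_m$, between any two sites, are bounded because the monodromy is elliptic. A $k$-refinement multiplies the values of solutions at even sites by factors in $[\exp(-p_k^{-11}),1]$, and $\sum p_k^{-11}<\infty$. For even $n$, the norms of $(u(n),u(n+2))$, $(u(n),u(n+1))$ and $(u(n+1),u(n+2))$ are comparable, with constants that depend only on $\lambda$. So there is $B\ge1$, independent of $i$ and $k$, which bounds all transfer matrices of $U_{i,k}$ at $E_m$.

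\underline{Step 2}. A common window. Expanding in powers of $E-E_m$, we get
\[
\|A_{U_{i,k}}(E)-A_{U_{i,k}}(E_m)\|\le B\big((1+B|E-E_m|)^{p_k}-1\big)\le\tfrac12
\]
on the interval $I_k=\{E:|E-E_m|\le1/(4B^2p_k)\}$. Thus $I_k\subset\Sigma_{U_{i,k}}$ for all $i$. Fix $j\geq k_m$ so large that $4p_j^{-18}\le|I_j|/(4r)$, and put $I=I_j$. By (\ref{Loss}),
\[
|I\setminus\Sigma_{U_{i,k}}|\le\frac{|I|}{4r}\qquad\text{for all }i\text{ and all }k\ge j.
\]

\underline{Step 3}. Concatenation. Let $k=k_{m+1}>j$, and let $K=K(|I|/4r)$ be as in (\ref{WeakPeriodic}). On a subset of $I$ of measure at least $|I|/2$, all powers of the $r$ monodromies $A_{U_{i,k-1}}(E)$ are bounded by $K$. The monodromy of $W^{(m)}$ is a product of $r$ such powers, so $|\Delta_{W^{(m)}}|\le2K^r$ on this subset. By Lemma~\ref{LevelLemma}, $|\Sigma_{W^{(m)}}|\ge|I|/(2eK^r)$. Therefore
\[
|\Sigma_{V^{(m+1)}}|\ge\frac{|I|}{2eK^r}-2p_k^{-9}\ge\frac{|I|}{6K^r}=:w_{m+1}
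\]
for large $k$. Neither $I$ nor $K$ depends on $k_{m+1}$.
\end{proof}

We also need to compare the dynamics of two potentials.

\begin{Lemma}\label{DuhamelLemma}
Let $p\ge\lambda^2$ and $\|V'\|,\|\tilde V\|\le10\lambda$. Suppose that $|V'(n)-\tilde V(n)|\le2p^{-20}$ for $|n|\le p/2$. Then
\[
\|e^{-itH_{V'}}\delta_0-e^{-itH_{\tilde V}}\delta_0\|\le1/p\qquad\text{for }0\le t\le p/100.
\]
\end{Lemma}
\begin{proof}
Expand $e^{-isH_{\tilde V}}\delta_0$ in the Dyson series with respect to the hopping term. The term of order $j$ is supported in $[-j,j]$ and has norm at most $(2s)^j/j!$. For $s\le p/100$ and $j>p/2$ this is at most $2^{-j}$, so $\|\Pi_{p/2}e^{-isH_{\tilde V}}\delta_0\|\le2^{1-p/2}$. By Duhamel's formula, the difference is at most $t(2p^{-20}+20\lambda\,2^{1-p/2})\le1/p$.
\end{proof}

\subsection{Proof of Theorem~\ref{MainTheorem}(ii)}
We choose the sequence $k_m$ inductively, starting from any allowed value of $k_1$. Let $m\ge2$ and suppose that $k_1,\dots,k_{m-1}$ have been chosen. Lemma~\ref{WindowLemma} provides $w_m$, and Lemma~\ref{TransportLemma} then provides $\kappa_m=\kappa(w_m/2)$. Both numbers are known before $k_m$ is selected. So we can take an allowed $k_m$ so large that, with $T_m=p_{k_m-1}/100$,
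\begin{itemize}
\item[(i)] $|\Sigma_{V^{(m)}}|\ge w_m$ and $4p_{k_m}^{-18}\le w_m/2$;
\item[(ii)] $T_m\ge2/\kappa_m$;
\item[(iii)] $f(T_m)\ge4/\kappa_m^2$.
\end{itemize}
Adding a constant to a potential does not change the measure of its spectrum. Hence (i) and (\ref{Loss}) give
\begin{equation}\label{Thick}
|\Sigma_U|\ge w_m/2\qquad\text{for all }U\in\mathcal F_k,\quad k_m\le k<k_{m+1}.
\end{equation}

Now let $\omega\in\Omega$ and $t>T_2$. Take $k$ with $p_{k-1}<100t\le p_k$, and $m\ge2$ with $k_m\le k<k_{m+1}$. Then $t>T_m$.

The $k$-cell of $\omega$ that contains the origin contains one of the intervals $[0,p_k/2]$ and $[-p_k/2,0]$. The two cases are symmetric, so assume the first. With $U$ and $c$ as in (\ref{Cell}) for this cell, define
\[
\tilde V(n)=\begin{cases}V_\omega(n),&n\le0,\\ U(n+\omega_k)+c,&n\ge1.\end{cases}
\]
By (\ref{Thick}) and (ii), Lemma~\ref{TransportLemma} applies to $\tilde V$ with $w=w_m/2$. By (\ref{Cell}), Lemma~\ref{DuhamelLemma} applies to $V_\omega$ and $\tilde V$ with $p=p_k$. Since $1/p_k\le1/T_m\le\kappa_m/2$, we get
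\[
\|\Pi_{\kappa_mt}\,e^{-itH_\omega}\delta_0\|\ge\kappa_m-\frac1{p_k}\ge\frac{\kappa_m}2.
\]
Finally, (iii) and the monotonicity of $f$ give $1/f(t)\le\kappa_m^2/4\le\kappa_m$. Therefore
\[
\|\Pi_{t/f(t)}\,e^{-itH_\omega}\delta_0\|^2\ge\frac{\kappa_m^2}4\ge\frac1{f(t)}.
\]
This proves Theorem~\ref{MainTheorem}(ii), with $t_0=T_2+1$. \qed

\medskip
\noindent\textit{Remark.} The example extends to every dimension. For $(\omega^1,\dots,\omega^d)\in\Omega^d$, consider on $l^2(\Z^d)$ the Schr\"odinger operator with potential $V_{\omega^1}(n_1)+\dots+V_{\omega^d}(n_d)$. For a.e.\ phase, products of one-dimensional eigenfunctions form an orthonormal basis of exponentially decaying eigenfunctions. The evolution of $\delta_0$ is a tensor product as well. Hence the inequality of Theorem~\ref{MainTheorem}(ii) holds for every phase and all $t\ge t_0$.

\begin{thebibliography}{99}

\bibitem{A} A. Avila, On the spectrum and Lyapunov exponent of limit periodic Schr\"odinger operators, Comm. Math. Phys. 288 (2009), 907--918.

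\bibitem{CFV} C. Cedzich, J. Fillman, L. Vel\'azquez, Absence of ballistic motion and presence of almost-ballistic motion for unitary operators with pure point spectrum, arXiv:2603.03114.

\bibitem{CS} W. Craig, B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, Comm. Math. Phys. 90 (1983), 207--218.

\bibitem{DF} D. Damanik, J. Fillman, One-Dimensional Ergodic Schr\"odinger Operators, I and II, Amer. Math. Soc., 2022 and 2024.

\bibitem{DGan} D. Damanik, Z. Gan, Limit-periodic Schr\"odinger operators in the regime of positive Lyapunov exponents, J. Funct. Anal. 258 (2010), 4010--4025.

\bibitem{DGor} D. Damanik, A. Gorodetski, An extension of the Kunz--Souillard approach to localization in one dimension and applications to almost-periodic Schr\"odinger operators, Adv. Math. 297 (2016), 149--173.

\bibitem{DT} D. Damanik, S. Tcheremchantsev, Upper bounds in quantum dynamics, J. Amer. Math. Soc. 20 (2007), 799--827.

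\bibitem{dOS} C. R. de Oliveira, M. S. Simsen, A Floquet operator with purely point spectrum and energy instability, Ann. Henri Poincar\'e 8 (2007), 1255--1277.

\bibitem{dRJLS} R. del Rio, S. Jitomirskaya, Y. Last, B. Simon, Operators with singular continuous spectrum, IV. Hausdorff dimensions, rank one perturbations, and localization, J. Anal. Math. 69 (1996), 153--200.

\bibitem{vDK} H. von Dreifus, A. Klein, A new proof of localization in the Anderson tight binding model, Comm. Math. Phys. 124 (1989), 285--299.

\bibitem{GKT} F. Germinet, A. Kiselev, S. Tcheremchantsev, Transfer matrices and transport for Schr\"odinger operators, Ann. Inst. Fourier 54 (2004), 787--830.

\bibitem{HJ} R. Han, S. Jitomirskaya, Quantum dynamical bounds for ergodic potentials with underlying dynamics of zero topological entropy, Anal. PDE 12 (2019), 867--902.

\bibitem{JM} S. Jitomirskaya, R. Mavi, Dynamical bounds for quasiperiodic Schr\"odinger operators with rough potentials, Int. Math. Res. Not. (2017), 96--120.

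\bibitem{JS} S. Jitomirskaya, H. Schulz-Baldes, Upper bounds on wavepacket spreading for random Jacobi matrices, Comm. Math. Phys. 273 (2007), 601--618.

\bibitem{JSS} S. Jitomirskaya, H. Schulz-Baldes, G. Stolz, Delocalization in random polymer models, Comm. Math. Phys. 233 (2003), 27--48.

\bibitem{L1} Y. Last, Zero measure spectrum for the almost Mathieu operator, Comm. Math. Phys. 164 (1994), 421--432.

\bibitem{L2} Y. Last, Quantum dynamics and decompositions of singular continuous spectra, J. Funct. Anal. 142 (1996), 406--445.

\bibitem{Lo} L. H. Loomis, A note on the Hilbert transform, Bull. Amer. Math. Soc. 52 (1946), 1082--1086.

\bibitem{NX} F. Nakano, X. Xia, Exact transport exponents for random mosaic operators, arXiv:2611.32132.

\bibitem{P} J. P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, Comm. Math. Phys. 88 (1983), 447--463.

\bibitem{S} B. Simon, Absence of ballistic motion, Comm. Math. Phys. 134 (1990), 209--212.

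\bibitem{W} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981), 9--15.

\end{thebibliography}

\end{document}
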